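\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Remark}{Remark}

\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Bounded degree spanning trees in random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $d\geq C\Delta^2$ is fixed then w.h.p.\ the random regular graph $G_{n,d}$ contains every $n$-vertex tree of maximum degree at most $\Delta$. This answers, for random regular graphs, a question of Alon, Krivelevich and Sudakov. The same argument (i) characterizes the graphs of growing girth that appear in random regular graphs of some constant degree and (ii) estimates the number of copies of all of them at once.
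\end{abstract}

\section{Introduction}
\subsection{Spanning trees}
Let $G_{n,d}$ be chosen uniformly from the $d$-regular graphs on $[n]$. Throughout, $d$ is fixed, $n\to\infty$ with $dn$ even, and w.h.p.\ means with probability $1-o(1)$. Let $\cT(n,\Delta)$ be the set of trees on $[n]$ with maximum degree at most $\Delta$. A graph is {\em $\cT(n,\Delta)$-universal} if it contains a copy of each of these trees.

An {\em $(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose non-trivial eigenvalues have absolute value at most $\lambda$. Alon, Krivelevich and Sudakov \cite{AKS} asked whether such a graph is $\cT(n,\Delta)$-universal once $d/\lambda$ exceeds a constant depending on $\Delta$. The basic example is $G_{n,d}$, for which $\lambda\leq 2\sqrt{d-1}+o(1)$ w.h.p.\ \cite{Fr}. As far as we know, this case was open even if one asks only for a single, arbitrary, prescribed tree. We settle it.

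\begin{theorem}\label{trees}
Fix $\Delta\geq2$ and $d\geq 2^{42}\Delta^2$. Then w.h.p.\ $G_{n,d}$ is $\cT(n,\Delta)$-universal.
\end{theorem}

\begin{Remark}\label{lower}
We have not tried to optimize the constant. For large $\Delta$ one needs $d=\Omega(\Delta\log\Delta)$. Indeed, some trees in $\cT(n,\Delta)$ have a dominating set of size $\lceil n/(\Delta-1)\rceil$, while w.h.p.\ every dominating set of $G_{n,d}$ has size $\Omega(n\log d/d)$, see \cite{AW}.
\end{Remark}

\subsubsection{Prior work on spanning trees}
\paragraph{Expanders} Building on Friedman and Pippenger \cite{FrP}, the paper \cite{AKS} shows that a large constant ratio $d/\lambda$ suffices for bounded degree trees with $(1-\varepsilon)n$ vertices. For spanning trees, Han and Yang \cite{HY} showed that a ratio of $\Delta^{O(\sqrt{\log n})}$ suffices. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e \cite{HMMP} reduced this to $O(\log^3n)$. Both results need $d$ to grow with $n$.

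\paragraph{Binomial Random Graphs} Montgomery \cite{M} proved that w.h.p.\ $G_{n,p}$ is $\cT(n,\Delta)$-universal if $p\geq C(\Delta)\log n/n$. See Cohen Antonir, Lichev and Zhukovskii \cite{CLZ} for recent work on universality in random graphs. The embeddings of $G_{n,p}$ into $G_{n,d}$ in \cite{KV,DFRS} transfer Montgomery's theorem to $\log n\ll d\ll n$.

\paragraph{Constant Degree} Here particular classes of trees have been treated. Robinson and Wormald \cite{RW} proved that $G_{n,d}$ is Hamiltonian w.h.p.\ for $d\geq3$, which deals with the path. Kahn, Lubetzky and Wormald \cite{KLW} found factors of random cubic graphs into long cycles of equal length, and used them to embed combs. Pavez-Sign\'e \cite{PS} dealt with trees that have linearly many leaves. Specially constructed universal graphs of bounded degree go back to Bhatt, Chung, Leighton and Rosenberg \cite{BCLR}.

\subsection{Spread graphs}
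Our proof uses very little about trees. Let $H$ be a graph on $[n]$ and let $\sigma$ be a uniformly random permutation of $[n]$. We call $H$ {\em $\kappa$-spread} if
\begin{equation}\label{spread}
\Pr(S\subseteq E(\sigma H))\leq \kappa^{-|S|}\qquad\text{for all }S\subseteq\binom{[n]}{2}.
\end{equation}
Let $\cH(n,K)$ be the set of $(n/K)$-spread graphs on $[n]$ with maximum degree at most $K$. We take the girth of a forest to be infinite.

\begin{theorem}\label{general}
Fix $K\geq1$ and $d\geq 2^{40}K^6$, and let $g=g(n)\to\infty$. Then w.h.p.\ $G_{n,d}$ contains a copy of every $H\in\cH(n,K)$ of girth at least $g$.
\end{theorem}

\begin{Remark}
Both hypotheses on $H$ are necessary. With probability bounded away from zero, $G_{n,d}$ has no cycle of a given fixed length. Suppose next that $G_{n,d}$ contains a copy of $H$ with probability at least $1/2$. Condition on this and pick one of the copies at random. By symmetry it is distributed as $\sigma H$. The configuration model shows that $G_{n,d}$ contains any given $s$ edges with probability at most $(K_0/n)^s$, where $K_0=K_0(d)$. So $H\in\cH(n,\max\{d,2K_0\})$.
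\end{Remark}

Here is a concrete case of Theorem \ref{general}.

\begin{theorem}\label{subdiv}
Fix $\Delta\geq2$ and $\varepsilon>0$, and let $d\geq d_0(\Delta,\varepsilon)$ be fixed. Then w.h.p.\ $G_{n,d}$ contains every $n$-vertex graph obtained from a multigraph of maximum degree at most $\Delta$ by replacing each edge with a path of length at least $\varepsilon\log n$.
\end{theorem}

Loops are allowed here, so this includes every 2-regular graph of girth at least $\varepsilon\log n$.

\subsubsection{Prior work}
Our starting point is the treatment of constrained Hamilton cycles by Frieze and Pegden \cite{FP}. To find a Hamilton cycle of $G_{n,p}$ that follows an arbitrary pattern of vertex colors, they verify only that such cycles are $\Omega(n)$-spread. The reason is that a set of edges falls into paths, and the position of one vertex of a path almost determines the positions of the others. The theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP} then produces the cycle, however irregular the pattern is. We follow this plan and use the same count, with the shape of a tree in the role of the pattern. The fact that bounded degree trees are spread is already in \cite{FKNP}.

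The theorem of \cite{FKNP} is not enough for us. It needs independent edges, it loses a factor $\log n$, and it finds one graph at a time. Our main work is Theorem \ref{main} below, which is a substitute for $G_{n,d}$ without these restrictions.

Several ingredients of its proof are known. Janson \cite{J94} used orthogonal expansions to count spanning subgraphs. The decomposition of functions on perfect matchings is classical, see Diaconis and Holmes \cite{DH}, although we prove what we need. Lemma \ref{cancel} uses the Hoeffding--Efron--Stein decomposition \cite{ES}, and is similar in spirit to the estimates for sparse Fourier coefficients of Eberhard, Manners and Mrazovi\'c \cite{EMM}. The exponential bound on the number of unlabeled trees plays a related role in the work of Mao, Wu, Xu and Yu \cite{MWXY} on correlated random graphs. Our last step is a uniform version of small subgraph conditioning \cite{RW,J95}.

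\subsection{The number of copies}
Let $X_H$ be the number of subgraphs of $G_{n,d}$ that are isomorphic to $H$.

\begin{theorem}\label{count}
Let $\omega\to\infty$ arbitrarily slowly. In each of Theorems \ref{trees}--\ref{subdiv}, w.h.p.
\[
\omega^{-1}\,\E X_H\leq X_H\leq \omega\,\E X_H
\]
simultaneously for all of the graphs $H$ in that theorem.
\end{theorem}

\section{Proof of Theorems \ref{trees}--\ref{count}}
All four theorems follow from the next one, which is proved in Section \ref{secmain}.

\begin{theorem}\label{main}
Fix $K,L\geq1$ and $d\geq2^{28}K^2L^2$, and let $\omega\to\infty$. Suppose that the non-empty family $\cH=\cH_n\subseteq\cH(n,K)$ satisfies the following.
\begin{enumerate}[(i)]
\item For every $j\geq1$, at most $L^j$ isomorphism classes of graphs with at most $j$ edges and no isolated vertices occur as subgraphs of members of $\cH$.
\item The minimum girth of a member of $\cH$ tends to infinity.
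\end{enumerate}
Then w.h.p.\ $0<\omega^{-1}\E X_H\leq X_H\leq\omega\E X_H$ for all $H\in\cH$.
\end{theorem}

We first check \eqref{spread}. This is the count from \cite{FP}, with components in place of paths. We write $(n)_v=n(n-1)\cdots(n-v+1)$.

\begin{lemma}\label{isspread}
Let $H$ be a graph on $[n]$ with maximum degree at most $\Delta$, and let $a\geq0$. Suppose that every subgraph of $H$ with $s$ edges can be turned into a forest by deleting at most $as/\log n$ edges. Then $H\in\cH(n,e^{a+2}\Delta)$.
\end{lemma}
\begin{proof}
Let $S$ have $s$ edges, which cover $v\leq2s$ vertices and form $c$ components. We can assume that $S$ is isomorphic to a subgraph of $H$. Then $s-v+c\leq as/\log n$. To embed $S$ in $H$, place one vertex of each component and then follow a spanning forest. This shows that there are at most $n^c\Delta^{v-c}$ embeddings. Since $(n)_v\geq(n/e)^v$,
\[
\Pr(S\subseteq E(\sigma H))\leq\frac{n^c\Delta^{v-c}}{(n)_v}\leq e^{2s}\Delta^sn^{-s}n^{s-v+c}\leq\left(\frac{e^{a+2}\Delta}{n}\right)^s.\qedhere
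\]
\end{proof}

\begin{lemma}\label{few}
Condition (i) holds with $L=16$ for any family of forests, and with $L=64K^2$ for any subfamily of $\cH(n,K)$.
\end{lemma}
\begin{proof}
Let $F$ be a graph counted in (i). Add isolated vertices until it has exactly $2j$ vertices. The number of rooted ordered forests on $2j$ vertices is a Catalan number and is at most $16^j$. This proves the first claim.

For the second, consider a component of $F$ with $v$ vertices and $s$ edges. A fixed copy of it lies in $\sigma H$ with probability at least $n^{-v}$, where $H$ is a member of the family containing $F$. So \eqref{spread} gives $s-v\leq s\log K/\log n$. Take a spanning tree of each component. In each component that has a cycle, choose one further edge, root the tree at one end of this edge and mark the other end. Root the other trees arbitrarily. There are at most $16^j4^j$ possibilities for the rooted forest and its marks. At most $y=\lfloor j\log K/\log n\rfloor$ edges of $F$ remain. They join non-isolated vertices, of which there are at most $n$, and so they can be chosen in at most $n^{2y}\leq K^{2j}$ ways.
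\end{proof}

For Theorem \ref{trees}, Lemma \ref{isspread} with $a=0$ gives $\cT(n,\Delta)\subseteq\cH(n,8\Delta)$. We apply Theorem \ref{main} with $K=8\Delta$ and $L=16$. For Theorem \ref{general} we apply it with $L=64K^2$.

Now let $H$ be as in Theorem \ref{subdiv}. A subgraph with $s$ edges contains at most $s/(\varepsilon\log n)$ of the subdividing paths in full. Deleting one edge from each of these leaves a forest. So Lemma \ref{isspread} applies with $a=1/\varepsilon$. The girth of $H$ is at least $\varepsilon\log n$, and Theorem \ref{subdiv} follows from Theorem \ref{general}. In each case Theorem \ref{main} also gives Theorem \ref{count}.

\section{Proof of Theorem \ref{main}}\label{secmain}
We work in the configuration model of Bollob\'as \cite{B}. Let $W=[n]\times[d]$ be a set of $N=dn$ {\em points}, divided into {\em cells} $\{v\}\times[d]$. A {\em pairing} $A$ is a set of disjoint pairs of points, and $W(A)$ is the set of points that it covers. Contracting the cells turns $A$ into a multigraph on $[n]$.

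Let $M$ be a uniformly random pairing that covers all of $W$. Its multigraph is simple with probability bounded away from zero, and conditional on this it is distributed as $G_{n,d}$. For a real function $f$ of $M$ we put $\|f\|=(\E f^2)^{1/2}$.

Given that $M$ contains $s$ specified pairs, the probability that it contains $t$ further specified pairs, all of these pairs being disjoint, is
\[
w_{s,t}=\prod_{l=1}^t\frac{1}{N-2s-2l+1}.
\]
We will only need $s,t\leq N/8$, in which case
\begin{equation}\label{w}
N^{-t}\leq w_{s,t}\leq (2/N)^t.
\end{equation}

Let $\Gamma$ be the group of permutations of $W$ that map cells to cells. We call a function or an event {\em invariant} if it is unchanged by $\Gamma$. For each $H\in\cH$ fix a pairing $A_H$ whose graph is $H$. Note that $|A_H|\leq Kn/2\leq N/8$. Let $\theta$ be uniform in $\Gamma$ and define
\[
\Lambda_H(M)=\frac{\Pr_\theta(\theta A_H\subseteq M)}{w_{0,|A_H|}}.
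\]
The orbit of $A_H$ consists of all pairings whose graph is isomorphic to $H$. So $\Lambda_H$ is the number of copies of $H$ in $M$ divided by its expectation. It is invariant, and for every $f$,
\begin{equation}\label{plant}
\E(\Lambda_Hf)=\E_\theta\,\E(f\mid \theta A_H\subseteq M).
\end{equation}

We bound $\min_H\Lambda_H$ and $\max_H\Lambda_H$ in four steps.
\begin{enumerate}[Step 1]
\item We write $\Lambda_H=1+\sum_{j\geq1}\Lambda_{H,j}$, where $\Lambda_{H,j}$ is the orthogonal component of degree $j$ in the pairs of $M$. We describe this component explicitly.
\item We show that invariance causes a large cancellation in such a component.
\item We combine this with the spread of $H$ and condition (i) to prove $\|\max_H|\Lambda_{H,j}|\,\|\leq4^{-j}$.
\item We deal with the components of bounded degree by conditioning on the numbers of short cycles.
\end{enumerate}

\subsection{Analysis of Step 1}
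Let $V_j$ be the linear span of the functions $\ind{A\subseteq M}$ with $|A|\leq j$. Thus $V_0$ consists of the constants. Let $U_j$ be the orthogonal complement of $V_{j-1}$ in $V_j$, and let $\Lambda_{H,j}$ be the orthogonal projection of $\Lambda_H$ onto $U_j$. Since $\Lambda_H\in V_{|A_H|}$ and $\E\Lambda_H=1$,
\begin{equation}\label{expand}
\Lambda_H=1+\sum_{1\leq j\leq N/8}\Lambda_{H,j}.
\end{equation}

Fix $1\leq j\leq N/8$ until the end of Step 3. Let $\Omega_j$ be the set of sequences $x=(x_1,\ldots,x_{2j})$ of distinct points. Put
\[
A(x)=\{\{x_1,x_2\},\ldots,\{x_{2j-1},x_{2j}\}\},\qquad W(x)=\{x_1,\ldots,x_{2j}\}.
\]
For real functions $h,q$ on $\Omega_j$ let $\ip{h,q}=\sum_xh(x)q(x)$, and define $\Phi h\in V_j$ by
\[
\Phi h(M)=\sum_{x\in\Omega_j}h(x)\ind{A(x)\subseteq M}.
\]
Call $q$ {\em degenerate} if there is an index $l$ such that $q(x)$ is determined by the coordinates other than $x_l$. Call $h$ {\em harmonic} if $h(x)$ depends only on $A(x)$ and $\ip{h,q}=0$ for every degenerate $q$.

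For a pairing $A$ with $|A|\leq N/8$ define
\begin{equation}\label{qA}
q_A(x)=\ind{W(x)\subseteq W(A)}\sum_{B\subseteq A\cap A(x)}w_{|A|,\,j-|B|}.
\end{equation}

\begin{lemma}\label{cond}
If $h$ is harmonic then $\E(\Phi h\mid A\subseteq M)=\ip{h,q_A}$.
\end{lemma}
\begin{proof}
Let $\chi$ be the indicator function of $W(A)$. If $M$ contains both $A$ and $A(x)$ then each pair of $A(x)$ either belongs to $A$ or avoids $W(A)$. Hence $\Pr(A(x)\subseteq M\mid A\subseteq M)$ equals
\[
\sum_{I\subseteq[j]}w_{|A|,\,j-|I|}\prod_{i\in I}\ind{\{x_{2i-1},x_{2i}\}\in A}\prod_{i\notin I}(1-\chi(x_{2i-1}))(1-\chi(x_{2i})).
\]
Expand the last product. A term in which some factor contributes its $1$ is degenerate, and so it is orthogonal to $h$. We can therefore replace this product by $\prod_{i\notin I}\chi(x_{2i-1})\chi(x_{2i})$. The sum then becomes $q_A(x)$.
\end{proof}

\begin{lemma}\label{iso}
$\Phi$ is a linear bijection from the harmonic functions onto $U_j$. For harmonic $h$,
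\begin{equation}\label{norm}
\|\Phi h\|^2\geq \frac{2^jj!}{N^j}\ip{h,h}.
\end{equation}
\end{lemma}
\begin{proof}
If $|A|<j$ then $q_A=0$. So Lemma \ref{cond} shows that $\Phi h\in U_j$ for harmonic $h$.

Next let $q$ be degenerate, say with $l=2j$. If the first $j-1$ pairs of $x$ lie in $M$ and $x_{2j-1}$ is any other point, then exactly one choice of $x_{2j}$ gives $A(x)\subseteq M$. Summing over $x_{2j}$ shows that $\Phi q\in V_{j-1}$.

Any function on $\Omega_j$ is a sum of degenerate functions and a function $h$ orthogonal to all degenerate functions. Average $h$ over the $2^jj!$ permutations of the coordinates that preserve $A(x)$. This makes $h$ harmonic and does not change $\Phi h$. So $V_j$ is spanned by $V_{j-1}$ and the images of harmonic functions. Hence $\Phi$ maps onto $U_j$.

It remains to prove \eqref{norm}, which also gives injectivity. By Lemma \ref{cond},
\begin{align*}
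\|\Phi h\|^2&=\sum_{y\in\Omega_j}h(y)\,w_{0,j}\,\ip{h,q_{A(y)}}\\
&=w_{0,j}\sum_{x,y:\,W(x)=W(y)}h(x)h(y)\sum_{B\subseteq A(x)\cap A(y)}w_{j,\,j-|B|}\\
&=w_{0,j}\sum_{S,B}w_{j,\,j-|B|}\Bigg(\sum_{x:\,W(x)=S,\ A(x)\supseteq B}h(x)\Bigg)^2.
\end{align*}
Here $S$ runs over the sets of $2j$ points and $B$ over the pairings with $W(B)\subseteq S$. All terms are non-negative, and those with $|B|=j$ add up to $w_{0,j}2^jj!\ip{h,h}$. Now use \eqref{w}.
\end{proof}

By Lemma \ref{iso}, for each function $q$ on $\Omega_j$ there is a unique $\Psi q\in U_j$ such that
\begin{equation}\label{Psi}
\E(\Psi q\cdot\Phi h)=\ip{h,q}\qquad\text{for all harmonic }h.
\end{equation}
The map $\Psi$ is linear. From \eqref{plant} and Lemma \ref{cond} we obtain
\begin{equation}\label{comp}
\Lambda_{H,j}=\Psi q_H,\qquad\text{where }q_H=\E_\theta\, q_{\theta A_H}.
\end{equation}

\subsection{Analysis of Step 2}
\begin{lemma}\label{cancel}
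If $q$ is an invariant function on $\Omega_j$ then $\|\Psi q\|\leq(32d^{3/2}n)^j\max_x|q(x)|$.
\end{lemma}
\begin{proof}
We can assume that $|q|\leq1$. Extend $q$ to $W^{2j}$ by making it zero outside $\Omega_j$. It is still invariant. For $x,y\in W^{2j}$ and $I\subseteq[2j]$, let $x^I$ be obtained from $x$ by replacing $x_l$ with $y_l$ for all $l\in I$. With $y$ uniform in $W^{2j}$, put
\[
D(x,y)=\sum_{I\subseteq[2j]}(-1)^{|I|}q(x^I),\qquad \tilde q(x)=\E_yD(x,y).
\]
The terms of $\tilde q$ with $I\neq\emptyset$ are degenerate on $\Omega_j$. So $\ip{h,q}=\ip{h,\tilde q}$ for harmonic $h$.

Say that distinct indices $l,l'$ {\em collide} if some cell meets both $\{x_l,y_l\}$ and $\{x_{l'},y_{l'}\}$. Suppose that $l$ collides with no other index. Then some element of $\Gamma$ maps $x_l$ to $y_l$ and fixes $x_{l'},y_{l'}$ for all $l'\neq l$. So the terms $I$ and $I\cup\{l\}$ cancel for each $I\not\ni l$, and $D(x,y)=0$.

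Thus if $D(x,y)\neq0$ then either $j$ of the indices each collide with a smaller index, or $j$ of them each collide with a larger index. Let $x$ also be uniform in $W^{2j}$, and expose the pairs $(x_l,y_l)$ in increasing or decreasing order. The exposed points occupy at most $4j$ cells. So, whatever the history, the next index collides with an exposed one with probability at most $8j/n$. Hence
\[
\Pr(D(x,y)\neq0)\leq2\binom{2j}{j}\left(\frac{8j}{n}\right)^j\leq\left(\frac{32j}{n}\right)^j.
\]
Since $|D|\leq4^j$, Jensen's inequality gives
\[
\ip{\tilde q,\tilde q}\leq N^{2j}\,\E_{x,y}D(x,y)^2\leq N^{2j}\left(\frac{512j}{n}\right)^j.
\]

Let $h$ be the harmonic function with $\Phi h=\Psi q$. By \eqref{Psi}, the Cauchy--Schwarz inequality and \eqref{norm},
\[
\|\Psi q\|^4=\ip{h,\tilde q}^2\leq\frac{N^j}{2^jj!}\,\|\Psi q\|^2\,\ip{\tilde q,\tilde q}.
\]
As $j!\geq(j/e)^j$, we get $\|\Psi q\|^2\leq(256eN^3/n)^j\leq(2^{10}d^3n^2)^j$.
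\end{proof}

\subsection{Analysis of Step 3}
The family $\cH$ can have exponentially many members, which is too many for a union bound. But the functions $q_H$ all lie in a space whose dimension is exponential only in $j$. Let
\[
Y_j=\max_{H\in\cH}|\Lambda_{H,j}|.
\]

\begin{lemma}\label{uniform}
$\|Y_j\|\leq(2^{12}KL/\sqrt d)^j\leq4^{-j}$.
\end{lemma}
\begin{proof}
By \eqref{qA} and \eqref{comp},
\begin{equation}\label{qH}
q_H(x)=\sum_{B\subseteq A(x)}w_{|A_H|,\,j-|B|}\,\Pr_\theta\big(B\subseteq\theta A_H,\ W(x)\subseteq W(\theta A_H)\big).
\end{equation}
Call the points of $W(x)\setminus W(B)$ {\em loose}. Form the multigraph whose vertices are the cells meeting $W(x)$ and whose edges are the pairs of $B$, and label each vertex with its number of loose points. The {\em shape} of $(x,B)$ is the isomorphism class of this labeled multigraph.

If $(x,B)$ and $(x',B')$ have the same shape then some element of $\Gamma$ maps $B$ to $B'$ and $W(x)$ to $W(x')$. So the summand in \eqref{qH} depends only on $H$ and the shape $F$. We denote it by $a_H(F)$. Then
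\begin{equation}\label{shapes}
q_H=\sum_Fa_H(F)\,u_F,\qquad u_F(x)=|\{B\subseteq A(x):(x,B)\text{ has shape }F\}|.
\end{equation}
The function $u_F$ is invariant, is bounded by $2^j$, and does not depend on $H$.

We first count the shapes for which $a_H(F)\neq0$ for some $H\in\cH$. The edges of such a shape form a graph isomorphic to a subgraph of $H$, with $i\leq j$ edges. By (i) there are at most $L^j$ choices for this graph. Add isolated vertices until there are $2j$ vertices, distribute the $2(j-i)$ loose points among them in at most $2^{4j}$ ways, and discard the unused vertices. So there are at most $(16L)^j$ such shapes.

We next bound $a_H(F)$ for a shape with $i$ edges. Let $\sigma$ be the permutation of the cells induced by $\theta$. The $i$ edges given by $B$ must lie in $\sigma H$. By \eqref{spread} this has probability at most $(K/n)^i$.

Given $\sigma$, the edges of $\sigma H$ at a vertex are assigned to distinct points of its cell uniformly at random, and independently for different cells. Consider a cell with $r$ points covered by $B$ and $t$ loose points. We need $r+t\leq K\leq d/2$. The edges assigned to the first $r$ points are prescribed, and there are at most $K^t$ choices for the edges assigned to the loose points. So the cell satisfies its requirements with probability at most $K^t/(d)_{r+t}\leq K^t(2/d)^{r+t}$. Using \eqref{w} and $2K^2/d\leq K$, we find that
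\[
a_H(F)\leq\left(\frac{2}{dn}\right)^{j-i}\left(\frac Kn\right)^iK^{2(j-i)}\left(\frac2d\right)^{2j}\leq\left(\frac{4K}{d^2n}\right)^j.
\]

By \eqref{comp} and \eqref{shapes}, for every $M$ we now have $Y_j\leq(4K/(d^2n))^j\sum_F|\Psi u_F|$, where the sum is over the shapes counted above. The triangle inequality and Lemma \ref{cancel} give
\[
\|Y_j\|\leq\left(\frac{4K}{d^2n}\right)^j(16L)^j(32d^{3/2}n)^j\,2^j=\left(\frac{2^{12}KL}{\sqrt d}\right)^j.\qedhere
\]
\end{proof}

Together with \eqref{expand}, this gives
\begin{equation}\label{third}
\Big\|\max_{H\in\cH}|\Lambda_H-1|\,\Big\|\leq\frac13.
\end{equation}
So $M$ contains all members of $\cH$ with probability at least $8/9$. The last step raises this to $1-o(1)$ without increasing $d$.

\subsection{Analysis of Step 4}
Fix $k\geq1$. Let $Z_i$ be the number of cycles of length $i$ in the multigraph of $M$, where loops have length 1 and pairs of parallel edges have length 2. Then $Z=(Z_1,\ldots,Z_k)$ converges in distribution to a vector of independent Poisson variables with means $\lambda_i=(d-1)^i/(2i)\geq1$, see \cite{B}.

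Let $\cE$ be the event that no subgraph with at most $k$ edges has more edges than vertices. A first moment calculation gives $\Pr(\cE)=1-O(1/n)$. For a vector $z$ of non-negative integers let $\cA_z=\cE\cap\{Z=z\}$.

\begin{lemma}\label{lowdeg}
Every invariant $f\in V_k$ is constant on each $\cA_z$.
\end{lemma}
\begin{proof}
A sequence $x\in\Omega_j$ defines a partition of $[2j]$, in which two indices share a block when their points share a cell. This partition determines the orbit of $x$ under $\Gamma$. For a partition $\tau$, let $c_\tau(M)$ be the number of $x$ with partition $\tau$ and $A(x)\subseteq M$. For $j=0$ we put $c_\emptyset=1$. Averaging over $\Gamma$ shows that $f$ is a linear combination of the $c_\tau$ with $j\leq k$. We prove that $c_\tau$ is constant on $\cA_z$ by induction on $j$, and for fixed $j$ by induction on the number of blocks.

Suppose that $\tau$ has a singleton block. We can assume that it is $\{2j\}$. Let $\tau'$ and $\tau''$ be the restrictions of $\tau$ to $[2j-1]$ and $[2j-2]$. Given a sequence counted by $c_{\tau''}$, the number $b$ of choices for $x_{2j-1}$ that produce $\tau'$ depends only on $\tau',n,d$. The point $x_{2j}$ is then determined by $M$. So $bc_{\tau''}=\sum_{\tau^*}c_{\tau^*}$, where $\tau^*$ runs over the partitions of $[2j]$ that restrict to $\tau'$. One of these is $\tau$ and the others have fewer blocks. The claim follows by induction.

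If $\tau$ has no singleton then it describes a multigraph of minimum degree at least two. If this has more edges than vertices then $c_\tau=0$ on $\cE$. Otherwise it is a disjoint union of cycles, say $r_i$ of length $i$. On $\cE$, distinct cycles of total length at most $k$ are vertex disjoint. So there $c_\tau$ is a fixed multiple of $\prod_i(Z_i)_{r_i}$.
\end{proof}

Let $\cZ$ be the finite set of vectors $z$ with $\sum_{i\leq k}(z_i-\lambda_i)^2/\lambda_i\leq k^2$. For the limiting Poisson variables this sum has mean $k$. So by the Markov inequality,
\begin{equation}\label{typical}
\Pr\Big(\bigcup_{z\in\cZ}\cA_z\Big)\geq1-\frac1k-o(1).
\end{equation}

\begin{lemma}\label{poisson}
If $n$ is large then $\E(\Lambda_H\mid\cA_z)\geq2^{-k}$ for all $H\in\cH$ and $z\in\cZ$.
\end{lemma}
\begin{proof}
If not, then the inequality fails along a subsequence for one fixed $z\in\cZ$ and some $H=H_n$. Let $\Pr_H$ denote probability conditional on $A_H\subseteq M$. By \eqref{plant}, $\E(\Lambda_H\mathbf{1}_{\cA})=\Pr_H(\cA)$ for every invariant event $\cA$. In particular $\E(\Lambda_H\mid\cA_z)=\Pr_H(\cA_z)/\Pr(\cA_z)$.

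Let $F$ be a fixed multigraph with $v$ vertices and $s$ edges. By (ii), for large $n$ the edges that a copy of $F$ shares with $A_H$ form a forest. If this forest has $i$ edges then there are $O(n^{v-i})$ ways to place $F$, because degrees are bounded. The other $s-i$ pairs are present with probability $O(n^{i-s})$. So under $\Pr_H$ the expected number of copies of $F$ is $O(n^{v-s})$. In the same way, the expected number through a given cell is $O(n^{v-s-1})$. It follows that $\Pr_H(\cE)\to1$ and that the means of the $Z_i$ are bounded. We pass to a further subsequence on which these means converge, say to $\lambda_i(1+\delta_i)$.

A joint factorial moment of $Z$ under $\Pr_H$ is the expected number of tuples of distinct cycles with given lengths. If two of the cycles share a vertex then the union of the tuple has more edges than vertices. So such tuples contribute $O(1/n)$. For vertex disjoint potential cycles, the probability that all are present is $1+O(1/n)$ times the product of their probabilities, by the formula for $w_{s,t}$. The sum of these products over tuples that are not vertex disjoint is $O(1/n)$, by the bound for copies through a given cell. Hence the factorial moments converge to those of independent Poisson variables with means $\lambda_i(1+\delta_i)$. Therefore, for each fixed vector $m$,
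\begin{equation}\label{ratio}
\E(\Lambda_H\mid\cA_m)\to\prod_{i=1}^k(1+\delta_i)^{m_i}e^{-\lambda_i\delta_i}.
\end{equation}

By Jensen's inequality and \eqref{third},
\[
\sum_m\Pr(\cA_m)\,\E(\Lambda_H\mid\cA_m)^2\leq\E\Lambda_H^2\leq\frac{10}{9}.
\]
By \eqref{ratio} and Fatou's lemma, the left side has lower limit at least $\exp(\sum_i\lambda_i\delta_i^2)$. So $\sum_i\lambda_i\delta_i^2\leq1/9$. In particular $|\delta_i|\leq1/3$, and so $\log(1+\delta_i)\geq\delta_i-\delta_i^2$.

Since $z\in\cZ$, we have $z_i\leq(k+1)\lambda_i$. Using the Cauchy--Schwarz inequality, the logarithm of the limit in \eqref{ratio} at $m=z$ is at least
\[
\sum_i(z_i-\lambda_i)\delta_i-\sum_iz_i\delta_i^2\geq-\frac k3-\frac{k+1}{9}>-k\log2.
\]
This is a contradiction.
\end{proof}

Now let $R=\sum_{k<j\leq N/8}Y_j$. Define $\bar R$ to be $\E(R\mid\cA_z)$ on each $\cA_z$, and zero outside $\cE$. By Lemma \ref{uniform},
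\[
\E(R+\bar R)\leq2\,\E R\leq4^{-k}.
\]
The function $1+\sum_{j\leq k}\Lambda_{H,j}$ is the projection of $\Lambda_H$ onto $V_k$. It is invariant, because $\Gamma$ preserves both $V_k$ and the inner product. So by Lemma \ref{lowdeg} it is constant on $\cA_z$. It differs from $\Lambda_H$ by at most $R$. Hence for large $n$, on $\cA_z$ with $z\in\cZ$, Lemma \ref{poisson} gives
\[
\Lambda_H\geq\E(\Lambda_H\mid\cA_z)-R-\bar R\geq2^{-k}-R-\bar R\qquad\text{for all }H\in\cH.
\]
From \eqref{typical} and the Markov inequality we conclude that
\[
\limsup_{n\to\infty}\Pr\Big(\min_{H\in\cH}\Lambda_H<2^{-k-1}\Big)\leq\frac1k+2^{1-k}.
\]

Here $k$ is arbitrary, and $\E\max_H\Lambda_H\leq4/3$ by \eqref{third}. So for each $\varepsilon>0$ there is a constant $b$ such that, for large $n$, with probability at least $1-\varepsilon$,
\begin{equation}\label{tight}
1/b\leq\Lambda_H\leq b\qquad\text{for all }H\in\cH.
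\end{equation}
The multigraph of $M$ is simple with probability bounded away from zero. So the same statement holds conditional on this event, with a different $b$. Under this conditioning $\Lambda_H$ is a deterministic positive multiple of $X_H$. Its conditional mean is at most $1/\Pr(\text{simple})$, and is bounded away from zero, uniformly in $H$, by \eqref{tight} with $\varepsilon=1/2$. So $\E X_H>0$, and $X_H/\E X_H$ is within a constant factor of $\Lambda_H$, uniformly in $H$. Theorem \ref{main} now follows from \eqref{tight}.

\section{Comments and open problems}
The question of Alon, Krivelevich and Sudakov for arbitrary $(n,d,\lambda)$-graphs is not settled here. The expansion \eqref{expand} is valid for every $d$-regular graph, but we can only bound its terms on average.

Remark \ref{lower} and Theorem \ref{trees} place the least degree needed for $\cT(n,\Delta)$-universality between $\Omega(\Delta\log\Delta)$ and $O(\Delta^2)$. We expect the lower bound to be the truth. It would also be interesting to know whether $K^6$ can be replaced by $K^{1+o(1)}$ in Theorem \ref{general}.

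Finally, our proof is not constructive. Is there a polynomial time algorithm that w.h.p.\ finds a given tree from $\cT(n,\Delta)$ in $G_{n,d}$, when $d$ is a large constant?

\end{document}
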